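\documentclass{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{dsfont}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Notation}[Definition]{Notation}

\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}

\theoremstyle{remark}
\newtheorem{Remark}[Definition]{Remark}

\theoremstyle{plain}
\newcommand{\thistheoremname}{}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]
  {\renewcommand{\thistheoremname}{#1}\begin{genericthm*}}
  {\end{genericthm*}}

\newcommand{\kk}{\mathds{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
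\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\title{Fusion Categories That Do Not Lift to Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a fusion category of rank 16 in characteristic 5 that does not lift to characteristic zero. This answers the lifting problem for fusion categories in the negative. In fact, its Grothendieck ring has no categorification in any other characteristic, and no fusion category Morita equivalent to it can be lifted.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This article is concerned with the role of separability in the theory of fusion categories and fusion 2-categories. Ostrik's theorem \cite{O1} describes the module categories over a fusion category in terms of algebras. Its categorification, due to D\'ecoppet \cite{D1}, describes the finite semisimple module 2-categories over a multifusion 2-category in terms of rigid algebras. In characteristic zero, all of these rigid algebras are separable \cite{D3}, and fusion 2-categories have since been classified \cite{DHJ+}.

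In positive characteristic, separability can fail, and part of the theory fails with it. It is observed in \cite{D1} that this already happens for the simplest rigid algebras, namely fusion 1-categories. However, the familiar inseparable fusion categories are all reductions of fusion categories in characteristic zero. One might therefore hope that characteristic $p$ produces no new fusion categories, and that inseparability only records the way in which old ones degenerate. Our main theorem shows that this is not the case.

\subsection*{Lifting Separable Fusion Categories}
\addcontentsline{toc}{subsection}{Lifting Separable Fusion Categories}

Let $\kk$ be an algebraically closed field of characteristic $p>0$. A fusion category over $\kk$ is separable exactly when its global dimension is non-zero \cite{DSPS}. Etingof, Nikshych and Ostrik proved that such a category has a unique lift to the ring of Witt vectors of $\kk$ (theorem 9.3 of \cite{ENO}). Their result extends a theorem of Etingof and Gelaki on Hopf algebras \cite{EG}, and was complemented in \cite{E}. It is the standard tool for transporting theorems on fusion categories from characteristic zero to characteristic $p$.

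Without separability, the statement has to be weakened. For instance, $\mathbf{Vect}_{\mathbb{Z}/p}$ has several lifts. For $p\geq 5$, the Verlinde category $\mathrm{Ver}_p$ (see \cite{O2}) lifts only after a ramified extension, and its symmetric structure does not lift at all. What remains is the following question, which goes back to section 9 of \cite{ENO} (see also section 9.16 of \cite{EGNO}).

\begin{quote}
Does every fusion category over $\kk$ lift, as a monoidal category, to some local ring of characteristic zero?
\end{quote}

\noindent This is the analogue of the lifting problem for smooth projective varieties, which Serre answered negatively \cite{S}. To our knowledge, no counterexample was known for fusion categories.

\subsection*{An Inseparable Category That Does Not Lift}
\addcontentsline{toc}{subsection}{An Inseparable Category That Does Not Lift}

For $n\geq 1$, consider the commutative ring
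$$K_n:=\mathbb{Z}[\tau,x_1,\dots,x_n]\big/\big(\tau^2-1-\tau,\ \ x_i^2-1-x_i-\tau x_i\ \ (1\leq i\leq n)\big),$$
with the basis consisting of the $2^{n+1}$ square-free monomials. The rings $K_1$ and $K_2$ are Grothendieck rings of complex fusion categories. From $n=3$ onwards, the situation is entirely different.

\begin{namedthm*}{Theorem \ref{thm:main}}
Let $n\geq 3$. The based ring $K_n$ is the Grothendieck ring of a fusion category over an algebraically closed field $\kk$ if and only if $\kk$ has characteristic 5. Moreover, such a fusion category does not lift to any local ring in which $5\neq 0$.
\end{namedthm*}

\noindent For $n=3$, we obtain a fusion category of rank 16 that lifts neither to characteristic zero, nor even to the Witt vectors of length two.

The construction is guided by the 2-categorical point of view of \cite{D1}. Given a braided fusion category $\cB$, rigid algebras in the fusion 2-category $\mathbf{Mod}(\cB)$ correspond to multifusion categories with a central functor from $\cB$. If $\cB$ is symmetric, then such algebras can be tensored together over $\cB$ as often as one likes (compare \cite{DNO}). If $\cB$ is merely braided, one can pair an algebra over $\cB$ with an algebra over its reverse, but the process stops there. Now, the Fibonacci category $\cF$ is non-degenerate in characteristic zero, and becomes symmetric in characteristic 5. So we look for a fusion category that contains $\cF$ centrally, does not split as a product, and has good reduction at 5. The even part of the $E_8$ quantum subgroup of $SU(2)$ has these properties, even though 5 divides its global dimension.

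\begin{namedthm*}{Theorem \ref{thm:E8}}
Over an algebraically closed field of characteristic 5, there is a fusion category $\cE$ with Grothendieck ring $K_1$, whose Fibonacci subcategory $\cF$ has a central structure inducing a symmetric braiding.
\end{namedthm*}

\noindent The complex $E_8$ category is well known (see \cite{KO}). In order to reduce it modulo 5, we run an integral version of Bigelow's jellyfish algorithm \cite{B}. The $n$-th tensor power of $\cE$ over $\cF$ is then a fusion category $\cC_n$ with Grothendieck ring $K_n$.

Conversely, we show that the fusion rules remember how $\cC_n$ was made. In any categorification of $K_n$, each object $x_i$ singles out a braiding on the Fibonacci subcategory, and distinct objects single out opposite braidings. Three braidings can only be pairwise opposite if they are symmetric, and this forces $5=0$.

Finally, the failure of lifting is Morita invariant. In other words, it is a property of the semisimple 2-category of separable $\cC_n$-module categories.

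\begin{namedthm*}{Theorem \ref{thm:morita}}
Let $n\geq 3$. No fusion category Morita equivalent to $\cC_n$ lifts to a complete Noetherian local ring in which $5\neq 0$.
\end{namedthm*}

\noindent Our examples live in characteristic 5 only. We do not know whether every other prime supports a fusion category that does not lift.

\subsection*{Outline}
\addcontentsline{toc}{subsection}{Outline}

Section \ref{sec:prelim} fixes our conventions on fusion categories over local rings, and determines when the Fibonacci category can be symmetric. In section \ref{sec:E8}, we reduce the $E_8$ category and its central structure modulo 5. The categories $\cC_n$ are constructed in section \ref{sec:powers}. In section \ref{sec:obstruction}, we derive the obstruction to lifting, and prove theorems \ref{thm:main} and \ref{thm:morita}.

\section{Fusion Categories over Local Rings}\label{sec:prelim}

\subsection{Definitions}

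Throughout, $R$ is a commutative local ring. We suppress associators and unitors, and we use the name of an object for its identity morphism. We abbreviate $X^{\otimes a}$ to $X^a$.

\begin{Definition}
An additive $R$-linear category is \emph{split semisimple} if it has finitely many objects $X_i$, called \emph{simple}, such that $End(X_i)=R$, $Hom(X_i,X_j)=0$ for $i\neq j$, and every object is a finite direct sum of copies of the $X_i$. A \emph{fusion category over $R$} is a split semisimple rigid $R$-linear monoidal category whose unit $\one$ is simple.
\end{Definition}

Over an algebraically closed field, this is the usual notion. As finitely generated projective $R$-modules are free, a direct summand of a finite sum of simple objects is again such a sum. We will also use the following evident facts about split semisimple categories.
\begin{itemize}
\item Two objects are isomorphic if and only if they contain each simple object with the same multiplicity.
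\item A linear functor that sends the simple objects to pairwise non-isomorphic simple objects is fully faithful.
\item If a simple object $X$ occurs exactly once in $Y$, then $Hom(Y,X)$ is free of rank one, and its generators are split epimorphisms.
\end{itemize}

The Grothendieck ring of a fusion category over $R$ is always regarded as a based ring, with basis given by the simple objects. It is unchanged by extension of scalars along a homomorphism of local rings.

\begin{Definition}
Let $\kk$ be the residue field of $R$, and $\cC$ a fusion category over $\kk$. A \emph{lift} of $\cC$ to $R$ is a fusion category over $R$ whose extension of scalars to $\kk$, called its \emph{reduction}, is monoidally equivalent to $\cC$.
\end{Definition}

\subsection{Commutations}

\begin{Definition}
Let $\cB$ and $\cB'$ be full monoidal subcategories of a monoidal category. A \emph{commutation} between $\cB$ and $\cB'$ is a family of isomorphisms $c_{Y,Z}:Y\otimes Z\rightarrow Z\otimes Y$, natural in $Y\in\cB$ and $Z\in\cB'$, such that
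$$c_{Y,Z\otimes Z'}=(Z\otimes c_{Y,Z'})\circ(c_{Y,Z}\otimes Z'),\qquad c_{Y\otimes Y',Z}=(c_{Y,Z}\otimes Y')\circ(Y\otimes c_{Y',Z}).$$
A \emph{half-braiding} of a single object $Y$ with $\cB'$ is a family of isomorphisms $c_{Y,Z}$, natural in $Z\in\cB'$, satisfying the first of these equations.
\end{Definition}

The inverse of a commutation between $\cB$ and $\cB'$ is a commutation between $\cB'$ and $\cB$. Either of them restricts to a braiding on any full monoidal subcategory contained in both $\cB$ and $\cB'$.

A \emph{central structure} on a full monoidal subcategory $\cB$ of $\cC$ is a commutation between $\cB$ and $\cC$. It induces a braiding on $\cB$, and a braided functor from $\cB$ to the Drinfeld center $\cZ(\cC)$.

\begin{Definition}
A \emph{Fibonacci category} is a fusion category with two simple objects $\one$ and $\tau$ such that $\tau\otimes\tau\cong\one\oplus\tau$.
\end{Definition}

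\begin{Lemma}\label{lem:fib}
If a Fibonacci category over $R$ has a symmetric braiding, then $5=0$ in $R$.
\end{Lemma}
\begin{proof}
We use the canonical trace of a rigid symmetric monoidal category. The dimension $d$ of $\tau$ satisfies $d^2=1+d$. The symmetry $c_{\tau,\tau}$ acts on the summands $\one$ and $\tau$ of $\tau\otimes\tau$ by scalars $r$ and $s$ with $r^2=s^2=1$. The trace of $c_{X,X}$ is the dimension of $X$ for any object $X$, so that $d=r+sd$.

Thus $(1-s)d=r$, and $1-s$ is a unit. From $(1-s)(1+s)=0$, we get $s=-1$, whence $2d=r$ and $4d^2=1$. Since $4d^2=4+4d$, we have $4d=-3$. Consequently, $9=16d^2=4$.
\end{proof}

\section{Reducing the $E_8$ Category Modulo 5}\label{sec:E8}

\subsection{The Complex Category}

Set $q^{1/2}=e^{\pi i/60}$, and $[m]=(q^m-q^{-m})/(q-q^{-1})$. Let $\cV$ be the modular category associated to $\mathfrak{sl}_2$ at level 28, with simple objects $V_0,\dots,V_{28}$. We use its Temperley--Lieb presentation. That is, we choose the spherical structure for which $V_1$ is symmetrically self-dual, with duality morphisms $\ev$ and $\coev$ satisfying
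$$\ev\circ\coev=\delta:=-[2].$$
The braiding of $V_1$ with itself is $q^{1/2}\,\mathrm{id}+q^{-1/2}\,\coev\circ\ev$. The object $V_k$ is the image of the Jones--Wenzl idempotent $f_k$ on $V_1^k$.

The following result comes from sections 1, 4 and 6 of \cite{KO}. For the two assertions about the Drinfeld center, see section 3 of \cite{DMNO}.

\begin{Theorem}\label{thm:KO}
The object $V_0\oplus V_{10}\oplus V_{18}\oplus V_{28}$ is a connected commutative separable algebra in $\cV$. Its category of modules $\cG$ has the following properties.
\begin{enumerate}
\item It is a spherical fusion category. The free module functor $F:\cV\rightarrow\cG$ is monoidal, preserves the spherical structures, and lifts to a braided functor $\cV\rightarrow\cZ(\cG)$.
\item It has eight simple objects $X_0=\one,X_1,\dots,X_7$, where $X_1=F(V_1)$. The object $X_i\otimes X_1$ is the direct sum of the neighbours of $X_i$ in the graph
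$$\begin{array}{ccccccccccccc}
&&&&&&&&X_7&&&&\\
&&&&&&&&|&&&&\\
X_0&-&X_1&-&X_2&-&X_3&-&X_4&-&X_5&-&X_6.
\end{array}$$
\item The simple local modules are $X_0$ and $X_6$. They span a modular Fibonacci category, in which the twist of $X_6$ is $e^{4\pi i/5}$. This subcategory has a central structure in $\cG$, which induces the reverse of its braiding.
\end{enumerate}
\end{Theorem}

\begin{Notation}
We write $W:=X_1$, $x:=X_2$, and $\tau:=X_6$. We keep the symbols $\ev$, $\coev$, and $f_k$ for their images under $F$.
\end{Notation}

It follows from the graph that $F(V_k)\cong X_k$ for $k\leq 4$, and that $F(V_5)\cong X_5\oplus X_7$. The dimensions form an eigenvector of the adjacency matrix with eigenvalue $\delta$, which gives $\dim X_k=(-1)^k[k+1]$ for $k\leq 4$, and
\begin{equation}\label{eqn:dims}
\dim X_5=-\frac{[2][5]}{[3]},\qquad \dim X_6=\frac{[5]}{[3]},\qquad \dim X_7=-\frac{[5]}{[2]}.
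\end{equation}

We have $x\otimes x\cong\one\oplus x\oplus X_4$ by the fusion rules of $\cV$. Further, $W^2\cong\one\oplus x$ and $\tau\otimes W^2\cong\tau\oplus X_4$, so that $x\otimes\tau\cong\tau\otimes x\cong X_4$. Hence the objects $X_0,X_2,X_4,X_6$ span a fusion subcategory of $\cG$ with Grothendieck ring $K_1$.

\subsection{An Integral Form}

Fix an isomorphism of fields $\mathbb{C}\cong\overline{\mathbb{Q}}_5$, and let $\cO\subset\mathbb{C}$ correspond to the ring of integers. It is a valuation ring with residue field $\overline{\mathbb{F}}_5$. All roots of unity are units of $\cO$, and the fifth roots of unity reduce to $1$. As $q^2$ has order 30, its reduction has order 6. Therefore, $[1],\dots,[5]$ are units of $\cO$. By (\ref{eqn:dims}), so are the dimensions of all the simple objects of $\cG$.

Let $TL(a,b)\subset Hom_{\cG}(W^a,W^b)$ be the $\cO$-span of the Temperley--Lieb diagrams. These modules are closed under composition and tensor product, and they contain the braidings between powers of $W$. By Wenzl's recursion, they also contain $f_1,\dots,f_5$.

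Let $P\in End_{\cG}(W^5)$ be the idempotent that projects onto the summand $X_7$ of the image of $f_5$, so that $P=f_5Pf_5$. Write $\coev_a:\one\rightarrow W^{2a}$ and $\ev_a:W^{2a}\rightarrow\one$ for the nested cups and caps, and set
$$\widehat{P}:=(P\otimes W^5)\circ\coev_5:\one\rightarrow W^{10}.$$

\begin{Lemma}\label{lem:relations}
The morphism $\widehat{P}$ satisfies the following relations.
\begin{enumerate}
\item Applying $\ev$ to two adjacent strands of $\widehat{P}$ gives an element of $TL(0,8)$.
\item We have $(W^5\otimes\ev_5\otimes W^5)\circ(\widehat{P}\otimes\widehat{P})=\widehat{P}$.
\item We have $W\otimes\widehat{P}=\beta\circ(\widehat{P}\otimes W)$ for some $\beta$ in $TL(11,11)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
A cap on two of the first five strands, or on two of the last five, gives zero because $P=f_5Pf_5$. The cap on the fifth and sixth strands gives $(P'\otimes W^4)\circ\coev_4$, where $P'$ is the right partial trace of $P$. We have $P'=f_4P'f_4$, and the image of $f_4$ is simple. Comparing traces, we find that $P'=(\dim X_7/\dim X_4)f_4$, which lies in $TL(4,4)$. This proves 1.

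Relation 2 restates $P\circ P=P$. For 3, recall that $W$ has a half-braiding with all of $\cG$, which agrees with the Temperley--Lieb braiding on powers of $W$. The relation expresses its naturality with respect to $\widehat{P}$.
\end{proof}

\begin{Definition}
We let $\cP(a,b)\subset Hom_{\cG}(W^a,W^b)$ be the $\cO$-span of the morphisms $T\circ(\widehat{P}^{\otimes r}\otimes W^a)$, where $r\geq 0$ and $T\in TL(10r+a,b)$.
\end{Definition}

These modules are closed under composition by the interchange law. They are plainly closed under $(-)\otimes W$, and they are closed under $W\otimes(-)$ by relation 3. So they form an $\cO$-linear monoidal subcategory $\cP$ of $\cG$, which contains the Temperley--Lieb diagrams and $P$.

The proof of the next result is Bigelow's jellyfish algorithm \cite{B}. The point is that, with the idempotent $P$ as generator, it never leaves the ring $\cO$.

\begin{Proposition}\label{prop:jellyfish}
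We have $\cP(0,0)=\cO$.
\end{Proposition}
\begin{proof}
Let $T$ be a crossingless matching of $10r$ points on a line. We show that $T\circ\widehat{P}^{\otimes r}$ lies in $\cO$ by induction on $r$, the case $r=0$ being trivial. Divide the points into $r$ consecutive blocks of ten.

Suppose that some arc has both ends in the same block. Then some arc joins two adjacent points of that block. By relation 1, one copy of $\widehat{P}$ can be replaced by an $\cO$-linear combination of Temperley--Lieb diagrams, and we conclude by induction.

Suppose now that every arc joins two distinct blocks. We claim that some block is joined only to adjacent blocks. This is clear if all the arcs join adjacent blocks. If not, choose an arc joining blocks $i$ and $j$ with $j-i\geq 2$ minimal. The arcs leaving block $i+1$ are enclosed by this arc. So they join blocks at distance less than $j-i$, and hence at distance one. This proves the claim.

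Such a block sends at least five of its ten arcs to one of its two neighbours. Thus, there are blocks $s$ and $s+1$ joined by at least five arcs. The points enclosed by the outermost of these arcs are matched among themselves, and never within a block. It follows that the last five points of block $s$ are joined to the first five points of block $s+1$ by nested arcs. By relation 2, two copies of $\widehat{P}$ can be replaced by one, and we conclude by induction.
\end{proof}

Let $\cG_{\cO}$ be the completion of $\cP$ under finite direct sums and splittings of idempotents. It is a rigid $\cO$-linear monoidal category with a faithful monoidal functor to $\cG$. By proposition \ref{prop:jellyfish}, the trace of any endomorphism in $\cG_{\cO}$ lies in $\cO$.

\begin{Proposition}\label{prop:integral}
The category $\cG_{\cO}$ is a fusion category over $\cO$, with the same Grothendieck ring as $\cG$.
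\end{Proposition}
\begin{proof}
We construct objects of $\cG_{\cO}$ that map to $X_0,\dots,X_7$, and that we denote by the same symbols, in such a way that
\begin{equation}\label{eqn:graph}
X_j\otimes W\cong\bigoplus_{k\text{ adjacent to }j}X_k\qquad\text{in }\cG_{\cO}.
\end{equation}
We start from $X_0=\one$ and $X_1=W$, and move outwards along the graph. Suppose that $X_j$ has been constructed as a summand of $X_i\otimes W$, where $X_i$ is its neighbour closer to $X_0$. Let $\iota$ and $\pi$ be the inclusion and the projection. The morphisms
$$\iota':=(\pi\otimes W)\circ(X_i\otimes\coev),\qquad \pi':=(X_i\otimes\ev)\circ(\iota\otimes W)$$
belong to $\cG_{\cO}$. The composite $\pi'\circ\iota'$ is the partial trace of $\iota\circ\pi$. It is therefore the scalar $\dim X_j/\dim X_i$, which is a unit. Hence $X_j\otimes W\cong X_i\oplus Y$ in $\cG_{\cO}$ for some object $Y$, whose image in $\cG$ is the sum of the other neighbours of $X_j$.

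If $X_j$ is an end of the graph, then $Y=0$ by faithfulness. If $X_j$ has two neighbours, we take $Y$ as the next object. If $j=4$, then $Y$ is the image of $f_5$, because $X_4$ occurs once in $W^4$, and $X_5$ and $X_7$ occur once in $W^5$. In this case, the idempotent $P$ splits $Y$ as $X_5\oplus X_7$ in $\cG_{\cO}$. This establishes (\ref{eqn:graph}).

There are no non-zero morphisms between distinct $X_i$, by faithfulness. An endomorphism of $X_i$ in $\cG_{\cO}$ is a scalar $\lambda$ such that $\lambda\dim X_i\in\cO$. As $\dim X_i$ is a unit, we get $End(X_i)=\cO$. By (\ref{eqn:graph}), every power of $W$ is a direct sum of copies of the $X_i$. The same then holds for every object of $\cG_{\cO}$. Finally, the multiplicities in a tensor product can be computed in $\cG$.
\end{proof}

\subsection{The Central Structure}

Let $\cF_{\cO}$ be the Fibonacci subcategory of $\cG_{\cO}$ spanned by $\one$ and $\tau$, and let $c$ be the central structure from part 3 of theorem \ref{thm:KO}.

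\begin{Lemma}\label{lem:central}
The isomorphisms $c_{Y,Z}$ define a central structure on $\cF_{\cO}$ in $\cG_{\cO}$.
\end{Lemma}
\begin{proof}
The required equations can be checked in $\cG$. So we only have to show that $c_{\tau,Z}$ and its inverse belong to $\cG_{\cO}$ for every $Z$. By naturality and multiplicativity, it is enough to treat the case $Z=W$.

The objects $\tau\otimes W$ and $W\otimes\tau$ are both isomorphic to $X_5$. Choose an isomorphism $u$ between them in $\cG_{\cO}$, and write $c_{\tau,W}=\lambda u$ with $\lambda\in\mathbb{C}^{\times}$. Naturality with respect to $\ev$ gives
$$\lambda^2\,(\ev\otimes\tau)\circ(W\otimes u)\circ(u\otimes W)=\tau\otimes\ev.$$
Since $\delta$ is a unit, both $(\ev\otimes\tau)\circ(W\otimes u)\circ(u\otimes W)$ and $\tau\otimes\ev$ are split epimorphisms onto $\tau$ in $\cG_{\cO}$. Composing with a section of each in turn, we find that $\lambda^2$ and $\lambda^{-2}$ lie in $End(\tau)=\cO$. As $\cO$ is a valuation ring, $\lambda$ is a unit.
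\end{proof}

\begin{Theorem}\label{thm:E8}
Over an algebraically closed field of characteristic 5, there is a fusion category $\cE$ with Grothendieck ring $K_1$, whose Fibonacci subcategory $\cF$ has a central structure inducing a symmetric braiding.
\end{Theorem}
\begin{proof}
By extension of scalars, we may work over $\overline{\mathbb{F}}_5$. Let $\cE$ be the reduction of the fusion subcategory of $\cG_{\cO}$ spanned by $X_0,X_2,X_4,X_6$. Its Grothendieck ring is $K_1$, and lemma \ref{lem:central} provides the central structure.

Over $\cO$, the balancing equation shows that $c_{\tau,\tau}^2$ acts on the two summands of $\tau\otimes\tau$ by powers of the twist of $\tau$. These are fifth roots of unity, so they reduce to $1$. Hence the braiding of $\cF$ is symmetric.
\end{proof}

\section{Tensor Powers over the Fibonacci Category}\label{sec:powers}

\subsection{Construction}

Let $\kk$ be algebraically closed of characteristic 5, and let $\cF\subset\cE$ be as in theorem \ref{thm:E8}. We form the $n$-fold relative tensor product of $\cE$ over $\cF$, as is done in characteristic zero in \cite{DNO}. As $\cF$ is not separable, the semisimplicity of the result has to be checked by hand.

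Because $\cF$ is symmetric, the tensor product functor $\mu:\cF^{\boxtimes n}\rightarrow\cF$ is symmetric monoidal. Its right adjoint $\mu^*$ is therefore lax symmetric monoidal, and
$$L:=\mu^*(\one)$$
is a commutative algebra in $\cF^{\boxtimes n}$. By rigidity, the projection formula holds: for every $Y$ in $\cF^{\boxtimes n}$, there is an isomorphism of right $L$-modules
\begin{equation}\label{eqn:projection}
Y\otimes L\cong\mu^*(\mu(Y)).
\end{equation}

The central structure gives a braided functor $\cF^{\boxtimes n}\rightarrow\cZ(\cE^{\boxtimes n})$, so that $L$ is a commutative algebra in $\cZ(\cE^{\boxtimes n})$. Consequently, right $L$-modules in $\cE^{\boxtimes n}$ form a monoidal category under $\otimes_L$, and the free module functor $\Phi:=(-)\otimes L$ is monoidal.

\begin{Definition}
We let $\cC_n$ be the category of those right $L$-modules in $\cE^{\boxtimes n}$ that are isomorphic to free modules.
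\end{Definition}

\subsection{Properties}

\begin{Proposition}\label{prop:Cn}
The category $\cC_n$ is a fusion category over $\kk$ with Grothendieck ring $K_n$.
\end{Proposition}
\begin{proof}
The category $\cC_n$ is the essential image of the linear monoidal functor $\Phi$, so it is additive, monoidal, and rigid.

Write $x_i$ and $\tau_i$ for the objects $x$ and $\tau$ placed in the $i$-th factor of $\cE^{\boxtimes n}$. Given $S\subseteq\{1,\dots,n\}$, let $x_S$ be the tensor product of the $x_i$ for $i\in S$. The simple objects of $\cE^{\boxtimes n}$ are the $x_S\otimes Y$ with $Y$ simple in $\cF^{\boxtimes n}$, and they are pairwise non-isomorphic. Thus, for any $Y,Y'$ in $\cF^{\boxtimes n}$, the space
$$Hom_{\cC_n}\big(\Phi(x_S\otimes Y),\Phi(x_{S'}\otimes Y')\big)\cong Hom_{\cE^{\boxtimes n}}(x_S\otimes Y,\ x_{S'}\otimes Y'\otimes L)$$
vanishes if $S\neq S'$. If $S=S'$, then, by (\ref{eqn:projection}), it is isomorphic to
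$$Hom_{\cF^{\boxtimes n}}(Y,Y'\otimes L)\cong Hom_{\cF}(\mu(Y),\mu(Y')).$$
It follows that each of the $2^{n+1}$ objects $\Phi(x_S)$ and $\Phi(x_S\otimes\tau_1)$ has endomorphism algebra $\kk$, and that there are no non-zero morphisms between distinct ones.

Again by (\ref{eqn:projection}), the isomorphism class of $\Phi(Y)$ only depends on that of $\mu(Y)$. So $\Phi(\tau_i)\cong\Phi(\tau_1)$ for all $i$, and every $\Phi(Y)$ is a direct sum of copies of $\Phi(\one)$ and $\Phi(\tau_1)$. Hence every object of $\cC_n$ is a direct sum of the objects listed above, and $\cC_n$ is a fusion category. The classes of $\Phi(\tau_1)$ and of the $\Phi(x_i)$ commute and satisfy the defining relations of $K_n$, because $\Phi$ is monoidal. The square-free monomials in them are the classes of the simple objects.
\end{proof}

\begin{Remark}\label{rem:two}
For $n=2$, there is a similar construction over $\mathbb{C}$. One pairs the even part of $\cG$ with its complex conjugate, whose Fibonacci subcategory carries the opposite braiding. The functor $\mu$ is then the forgetful functor from the Drinfeld center of the Fibonacci category, so $L$ is still commutative (see section 3 of \cite{DMNO}). The proof above shows that the result has Grothendieck ring $K_2$. The bound $n\geq 3$ in theorem \ref{thm:main} is therefore sharp.
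\end{Remark}

\section{The Obstruction to Lifting}\label{sec:obstruction}

\subsection{Commutations Forced by the Fusion Rules}

Let $\cA$ be an arbitrary fusion category over the local ring $R$ with Grothendieck ring $K_n$. We name its simple objects after the basis elements of $K_n$. Let $\cA_i$ be the fusion subcategory spanned by $\one$, $\tau$, $x_i$, and $\tau x_i$.

The object $\tau x_i$ occurs in $x_i^2$, and $\tau$ occurs in $x_i^3$. So every object of $\cA_i$ is a summand of a direct sum of powers of $x_i$. In particular, commutations and half-braidings with $\cA_i$ are determined by their values on these powers. Conversely, any natural and multiplicative family of isomorphisms defined on the powers extends to $\cA_i$.

\begin{Proposition}\label{prop:commute}
For $i\neq j$, there is a commutation between $\cA_i$ and $\cA_j$.
\end{Proposition}
\begin{proof}
Write $x=x_i$ and $y=x_j$, and choose an isomorphism $u:x\otimes y\rightarrow y\otimes x$. Moving each factor $x$ past each factor $y$ by means of $u$, we obtain isomorphisms
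$$u_{a,b}:x^a\otimes y^b\rightarrow y^b\otimes x^a.$$
They satisfy both multiplicativity equations by construction. We will show that they become natural once $u$ is rescaled.

By the fusion rules, the functors $y\otimes(-)$ and $(-)\otimes y$ are fully faithful on $\cA_i$. So, for each $f:x^a\rightarrow x^{a'}$, there is a unique $\varphi(f):x^a\rightarrow x^{a'}$ such that $u_{a',1}\circ(f\otimes y)=(y\otimes\varphi(f))\circ u_{a,1}$. Moreover, $\varphi$ is a linear automorphism of $Hom(x^a,x^{a'})$. In the same way, moving $x$ past a morphism $g:y^b\rightarrow y^{b'}$ defines a linear automorphism $\psi$ of $Hom(y^b,y^{b'})$. Iterating, we get
\begin{align}
u_{a',b}\circ(f\otimes y^b)&=(y^b\otimes\varphi^b(f))\circ u_{a,b},\label{eqn:phi}\\
u_{a,b'}\circ(x^a\otimes g)&=(\psi^a(g)\otimes x^a)\circ u_{a,b}.\label{eqn:psi}
\end{align}
We have to arrange that $\varphi$ and $\psi$ are identities.

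The object $y$ occurs once in $y\otimes y$. Let $w$ be a generator of $Hom(y^2,y)$, so that $\psi(w)=\lambda w$ for a unit $\lambda$. Replacing $u$ by $\lambda u$ divides $\psi(w)$ by $\lambda$. We may therefore assume that $\psi(w)=w$.

Let $f:x^a\rightarrow x^{a'}$ be arbitrary. We compute $u_{a',1}\circ(f\otimes w)$ in two ways. Writing $f\otimes w=(f\otimes y)\circ(x^a\otimes w)$, and applying (\ref{eqn:phi}) followed by (\ref{eqn:psi}), we obtain
$$(w\otimes\varphi(f))\circ u_{a,2}.$$
Writing $f\otimes w=(x^{a'}\otimes w)\circ(f\otimes y^2)$, and applying (\ref{eqn:psi}) followed by (\ref{eqn:phi}), we obtain
$$(w\otimes\varphi^2(f))\circ u_{a,2}.$$
As $u_{a,2}$ is invertible and $w$ has a section, it follows that $y\otimes\varphi(f)=y\otimes\varphi^2(f)$. Thus $\varphi(f)=\varphi^2(f)$, and so $\varphi(f)=f$.

In particular, $\varphi(v)=v$ for a generator $v$ of $Hom(x^2,x)$. For any $g:y^b\rightarrow y^{b'}$, the same two computations, applied to $u_{1,b'}\circ(v\otimes g)$, give
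$$(\psi(g)\otimes v)\circ u_{2,b}=(\psi^2(g)\otimes v)\circ u_{2,b}.$$
As before, we conclude that $\psi(g)=g$.
\end{proof}

\begin{Lemma}\label{lem:unique}
The object $\tau$ has at most one half-braiding with $\cA_j$.
\end{Lemma}
\begin{proof}
Write $y=x_j$, and let $e$ and $e'$ be two half-braidings. Since $\tau\otimes y$ is simple, we have $e'_y=\lambda e_y$ for a unit $\lambda$, and hence $e'_{y\otimes y}=\lambda^2e_{y\otimes y}$. Let $w$ generate $Hom(y^2,y)$. By naturality,
$$\lambda\, e_y\circ(\tau\otimes w)=(w\otimes\tau)\circ e'_{y\otimes y}=\lambda^2\,(w\otimes\tau)\circ e_{y\otimes y}=\lambda^2\,e_y\circ(\tau\otimes w).$$
The morphism $e_y\circ(\tau\otimes w)$ is a split epimorphism onto a simple object, so $\lambda^2=\lambda$. Thus $\lambda=1$, and $e=e'$.
\end{proof}

\subsection{Main Theorem}

\begin{Proposition}\label{prop:obstruction}
If there is a fusion category over $R$ with Grothendieck ring $K_n$ for some $n\geq 3$, then $5=0$ in $R$.
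\end{Proposition}
\begin{proof}
We keep the notation of the previous subsection. Let $i\neq j$, and let $c$ be a commutation between $\cA_i$ and $\cA_j$, as supplied by proposition \ref{prop:commute}. The object $\tau$ belongs to both subcategories. So $c_{\tau,-}$ is a half-braiding of $\tau$ with $\cA_j$, and $(c_{-,\tau})^{-1}$ is a half-braiding of $\tau$ with $\cA_i$.

Together with lemma \ref{lem:unique}, this shows that $\tau$ has exactly one half-braiding with each $\cA_j$. Let $b_j$ be its value at $\tau$, which is an automorphism of $\tau\otimes\tau$. The previous paragraph gives
$$b_j=c_{\tau,\tau}=b_i^{-1}\qquad\text{whenever }i\neq j.$$
Therefore, $b_1=b_2^{-1}=b_3=b_1^{-1}$.

Now, a commutation $c$ between $\cA_2$ and $\cA_1$ restricts to a braiding on the Fibonacci subcategory spanned by $\one$ and $\tau$. We have $c_{\tau,\tau}^2=b_1^2=\mathrm{id}$, so this braiding is symmetric. We conclude by lemma \ref{lem:fib}.
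\end{proof}

\begin{Theorem}\label{thm:main}
Let $n\geq 3$. The based ring $K_n$ is the Grothendieck ring of a fusion category over an algebraically closed field $\kk$ if and only if $\kk$ has characteristic 5. Moreover, such a fusion category does not lift to any local ring in which $5\neq 0$.
\end{Theorem}
\begin{proof}
In characteristic 5, the category $\cC_n$ has Grothendieck ring $K_n$ by proposition \ref{prop:Cn}. The converse is proposition \ref{prop:obstruction} with $R=\kk$. The last assertion also follows from proposition \ref{prop:obstruction}, as a lift has the same Grothendieck ring as its reduction.
\end{proof}

\begin{Remark}
A fusion subcategory of a liftable fusion category is liftable. So no fusion category containing $\cC_3$ lifts to characteristic zero.
\end{Remark}

\subsection{Morita Invariance}

Let $\kk$ be an algebraically closed field. By Ostrik's theorem, a fusion category over $\kk$ is Morita equivalent to the fusion category $\cD$ exactly when it is equivalent to the category ${}_A\cD_A$ of bimodules over some algebra $A$ in $\cD$. The next proposition is a standard deformation argument, in the spirit of section 9 of \cite{ENO} and of \cite{E}. We include the proof because $\cD$ is not assumed to be separable.

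\begin{Proposition}\label{prop:morita}
Let $R$ be a complete Noetherian local ring with residue field $\kk$. Let $\cD$ be a fusion category over $\kk$, and $A$ an algebra in $\cD$ such that ${}_A\cD_A$ is a fusion category. If $\cD$ lifts to $R$, then so does ${}_A\cD_A$.
\end{Proposition}
\begin{proof}
Let $\widetilde{\cD}$ be a lift of $\cD$, and $\mathfrak{m}$ the maximal ideal of $R$. Note that a morphism in $\widetilde{\cD}$ is invertible as soon as its reduction is. As $\cD$ is semisimple, free bimodules are projective, and bar resolutions compute the $Ext$-groups of $A$-bimodules. These groups vanish in positive degrees because ${}_A\cD_A$ is semisimple. In particular, the Hochschild complex $Hom_{\cD}(A^{\bullet},A)$ is exact in positive degrees.

We first lift $A$. Choose an object $\widetilde{A}$ reducing to $A$, and a lift of the multiplication. If this lift is associative modulo $\mathfrak{m}^k$, then its associator modulo $\mathfrak{m}^{k+1}$ is a Hochschild 3-cocycle with coefficients in $\mathfrak{m}^k/\mathfrak{m}^{k+1}$. It is a coboundary, so the multiplication can be corrected to become associative modulo $\mathfrak{m}^{k+1}$. By completeness, we obtain an associative multiplication on $\widetilde{A}$.

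Let $i:\one\rightarrow\widetilde{A}$ lift the unit of $A$. The left multiplication $l_i$ by $i$ is invertible. The morphism $e:=l_i^{-1}\circ i$ satisfies $l_i\circ l_e=l_i$, so it is a left unit. There is a right unit for the same reason, and hence $\widetilde{A}$ is a unital algebra.

Let $M$ and $N$ be $\widetilde{A}$-bimodules in $\widetilde{\cD}$. Their two-sided bar complex, with terms $\bigoplus_{a+b=\bullet}Hom_{\widetilde{\cD}}(\widetilde{A}^a\otimes M\otimes\widetilde{A}^b,N)$, consists of finite free $R$-modules, and its reduction is exact in positive degrees. Its zeroth cohomology is therefore free, and commutes with reduction. In other words, bimodule maps $M\rightarrow N$ form a finite free $R$-module, which reduces to the space of bimodule maps between the reductions.

Every simple $A$-bimodule is a summand of a free one. It therefore lifts, since idempotents lift in finite $R$-algebras. By the previous paragraph, these lifts have endomorphism ring $R$ and are mutually orthogonal. Any $\widetilde{A}$-bimodule is a direct sum of them, because an isomorphism between reductions can be lifted. So the category of $\widetilde{A}$-bimodules is split semisimple, with reduction ${}_A\cD_A$.

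The multiplication of $A$ has a bimodule section. Lifting it, and correcting it by an automorphism, we get a bimodule section of the multiplication of $\widetilde{A}$. Relative tensor products over $\widetilde{A}$ are thus images of idempotents, so they exist and commute with reduction. Finally, lift the evaluation and coevaluation of a simple bimodule. The two zigzag composites are units of $R$. After rescaling, one of them is the identity. The other is then idempotent, and so it is the identity as well. Left and right duals are both obtained in this way, which proves rigidity.
\end{proof}

\begin{Theorem}\label{thm:morita}
Let $n\geq 3$. No fusion category Morita equivalent to $\cC_n$ lifts to a complete Noetherian local ring in which $5\neq 0$.
\end{Theorem}
\begin{proof}
If a fusion category Morita equivalent to $\cC_n$ lifts to such a ring, then so does $\cC_n$ by proposition \ref{prop:morita}. This contradicts theorem \ref{thm:main}.
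\end{proof}

\begin{Remark}
Consider the compact semisimple 2-category of separable $\cC_n$-module categories (see \cite{D2}). The endomorphism categories of its simple objects are fusion categories Morita equivalent to $\cC_n$. Theorem \ref{thm:morita} says that none of them lifts.
\end{Remark}

\begin{Remark}
The prime 5 enters the construction through theorem \ref{thm:E8} alone. To apply the method at another prime, one would need a fusion category that contains centrally, without splitting as a product, a symmetric fusion category whose symmetry does not lift. The Verlinde categories $\mathrm{Ver}_p$ are the natural candidates for the latter, but we know of no such example for $p\neq 5$.
\end{Remark}

\end{document}
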